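\documentclass{amsart}
\numberwithin{equation}{section}
\usepackage{amssymb}
\usepackage[colorlinks]{hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{rem}[thm]{Remark}

\newcommand\cB{{\mathcal B}}
\newcommand\cC{{\mathcal C}}
\newcommand\cE{{\mathcal E}}
\newcommand\cL{{\mathcal L}}
\newcommand\cR{{\mathcal R}}
\newcommand\cU{{\mathcal U}}
\newcommand\bE{{\mathbb E}}
\newcommand\bP{{\mathbb P}}
\newcommand\bR{{\mathbb R}}
\newcommand\bV{{\mathbb V}}
\newcommand\bZ{{\mathbb Z}}
\newcommand\bt{{\mathbf t}}
\newcommand\ve{\varepsilon}
\newcommand\vf{\varphi}
\newcommand\Id{{\mathbf 1}}

\begin{document}

\title{Weakly coupled tent maps violate the law of large numbers}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{abstract}
I prove that every mixing tent map, coupled to copies of itself through the mean field, violates the law of large numbers at arbitrarily small coupling strengths. Moreover, for almost every weak coupling, the variance of the mean field of $N$ units is at least of order $1/\log N$.
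\end{abstract}
\maketitle

\section{Introduction}
Large populations of chaotic maps interacting through their average have attracted much attention. For smooth, uniformly hyperbolic units the weak coupling regime is well understood: the population relaxes to a unique stationary state (see \cite{Ke, Ga, BLS} and the review \cite{Ta}). Units with a turning point behave differently. Kaneko \cite{Ka} saw in simulations that the variance of the mean field stops decreasing as the number of units grows, and called this a violation of the law of large numbers. For tent maps, formal arguments and numerics \cite{EP, CM, NK} predict that the stationary state is typically unstable, and that the mean field keeps oscillating, however small the coupling. Keller \cite{Ke} formulated the problem rigorously, in terms of the invariant measures of the finite systems, and found cases in which there is no violation. As far as I know, it has remained open whether the violation ever occurs for weakly coupled mixing tent maps.

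Here I show that it does, for every mixing slope. Several estimates use the norms of Liverani \cite{Li}, who measures a density by testing it against derivatives of $\alpha$-H\"older functions. In such a norm a translation by $t$ costs $|t|^\alpha$, while a branch of slope $s$ acts with the factor $s^{\alpha-1}$. The instability to be detected is very weak, so it matters that this factor can be tuned as close to one as we wish. Exponents slightly below one tell us for how long a unit remembers the mean field. Exponents slightly above one allow us to linearize with an error that grows more slowly than the unstable mode.

Section \ref{sec:spaces} describes the norms, and Section \ref{sec:model} contains the model and the main result. The last two sections deal with a single driven unit and with the finite system.

\section{The Banach spaces}\label{sec:spaces}
All measures are real and supported in $I=[-1,1]$, and densities are identified with measures. If $h$ has bounded variation, $Dh$ is its distributional derivative on $\bR$ and $V(h)=|Dh|(\bR)$. We write $\tau_t$ for the push-forward by $x\mapsto x+t$, and use it only when the result is again supported in $I$. For $\vf\in\cC^1(I)$ let
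\[
|\vf|_\alpha=\sup_{x\neq y}\frac{|\vf(x)-\vf(y)|}{|x-y|^\alpha}\quad(0\le\alpha\le1),\qquad |\vf|_{1+\gamma}=|\vf'|_\gamma\quad(0<\gamma\le1),
\]
and, for $\alpha\in[0,2]$,
\[
\|\mu\|_\alpha=\sup_{|\vf|_\alpha\le1}|\mu(\vf')|.
\]
We call $\cB_\alpha$ the completion of the space of measures of finite norm.

\begin{rem}
For $\alpha\le1$ these are, up to equivalence, the norms of \cite{Li}. In particular $\|\cdot\|_1$ is the total variation norm, which is the $L^1$ norm on densities. For $\alpha>1$ the norm is finite exactly when $\mu(1)=0$.
\end{rem}

\begin{lem}\label{lem:transl}
For $\alpha\in[0,1]$ and $\gamma\in(0,1]$,
\[
\begin{aligned}
&\|h\|_\alpha\le 2V(h), &&\|\tau_th-h\|_\alpha\le|t|^\alpha V(h),\\
&\|\tau_t\mu-\mu\|_{1+\gamma}\le|t|^\gamma\|\mu\|_1,\qquad &&\|Dh\|_{1+\gamma}\le2V(h)^{1-\gamma}\|h\|_1^\gamma .
\end{aligned}
\]
\end{lem}
\begin{proof}
The first two follow by integrating by parts, and the third from the definition. For the last, let $|\vf'|_\gamma\le1$. Extend $\vf'$ continuously by constants and let $g(x)$ be its average over $[x,x+\eta]$. Then $|g-\vf'|\le\eta^\gamma$ and $|g'|\le\eta^{\gamma-1}$, so $|Dh(\vf')|\le\eta^\gamma V(h)+\eta^{\gamma-1}\|h\|_1$. Take $\eta=\|h\|_1/V(h)$.
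\end{proof}

\begin{lem}\label{lem:push}
Let $S:I\to I$ be continuous and piecewise affine with slopes $\pm\lambda$. If $\alpha>1$, then $\|S_*\mu\|_\alpha\le\lambda^{\alpha-1}\|\mu\|_\alpha$. If $\alpha\le1$ and $S$ has at most $q$ affine pieces on the interval $J$, then
\[
\|S_*\Id_J\|_\alpha\le q^{1-\alpha}\lambda^{\alpha-1}|J|^\alpha .
\]
\end{lem}
\begin{proof}
The first claim holds since $|\vf'\circ S|_{\alpha-1}\le\lambda^{\alpha-1}|\vf'|_{\alpha-1}$. For the second, a piece $J'$ contributes $|\int_{J'}\vf'\circ S|\le\lambda^{-1}(\lambda|J'|)^\alpha|\vf|_\alpha$, and we sum by H\"older's inequality.
\end{proof}

\section{Globally coupled tent maps}\label{sec:model}
Fix $a\in(\sqrt2,2]$ and let $f(x)=1-a|x|$. For these slopes $f$ has a unique invariant density, which is mixing \cite{ITN}. Given $\ve>0$, define $F_N:I^N\to I^N$ by
\[
F_N(x)_i=(1-\ve)f(x_i)+\frac\ve N\sum_{j=1}^Nf(x_j).
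\]
Let $\mu_N$ be any absolutely continuous $F_N$-invariant probability.\footnote{Such measures exist for small $\ve$, see Lemma \ref{lem:LY}.} Let $\bV_N$ be the variance, under $\mu_N$, of the {\em mean field} $\frac1N\sum_jf(x_j)$.

\begin{thm}\label{thm:main}
For each $a\in(\sqrt2,2]$ there are $\ve_0>0$ and open sets $\cR\subset\cU\subset(0,\ve_0)$ such that the following holds, for every choice of the measures $\mu_N$.
\begin{itemize}
\item[(a)] $\cU$ has full Lebesgue measure in $(0,\ve_0)$, and for $\ve\in\cU$
\[
\liminf_{N\to\infty}\bV_N\log N>0.
\]
\item[(b)] $\cR$ meets $[\ve_1,2\ve_1]$ for all sufficiently small $\ve_1>0$, and for $\ve\in\cR$
\[
\liminf_{N\to\infty}\bV_N>0.
\]
\end{itemize}
\end{thm}

Some comments are in order.

\begin{rem}
For independent units $\bV_N$ would be of order $1/N$. In \cite{Ke} the law of large numbers is said to be violated if a nontrivial mixture of i.i.d.\ processes arises as a weak limit of the (permutation invariant) measures $\mu_N$. In case (b) every such limit is a nontrivial mixture, since $f(x_1)$ and $f(x_2)$ remain correlated. The theorem applies to ergodic $\mu_N$ as well, so the fluctuations are seen along single orbits.
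\end{rem}

\begin{rem}
The closest rigorous work known to me is \cite{Ke}. There a violation at weak coupling is excluded for $\cC^3$ expanding circle maps, and for tent maps whose critical orbit lands on a fixed point. (In our parametrization this must be read as a condition on the effective slope $(1-\ve)a$.) In other models several stationary states of the infinite system have been found, above a threshold coupling in \cite{BKZ} and at arbitrarily small coupling in \cite{Se}. Here the stationary density is unique, and the conclusion concerns the finite systems. The mechanism is not my discovery: the characteristic equation used below, and the role of eventually periodic critical orbits, appear at a formal level in \cite{EP, CM}.
\end{rem}

\begin{rem}
The formal theory suggests that the logarithm in (a) can be removed for almost every $\ve$. I do not prove this. The argument shows that the mean field leaves a fixed neighborhood of its stationary value within a time of order $\log N$, but only for $\ve\in\cR$ does it prevent a return. In any case the effect is tiny, see Theorem \ref{thm:main2}.
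\end{rem}

Theorem \ref{thm:main} will follow from an escape estimate (Lemma \ref{lem:escape}) and a no-return estimate (Lemma \ref{lem:trap}). We begin by viewing each unit as a driven tent map.\footnote{From now on $\ve<\ve_0$, and $\ve_0$ is decreased when needed. The positive constants $C_\#$, $c_\#$, and those implied by $\asymp$, depend only on $a$. In Sections \ref{sec:model} and \ref{sec:one} the same holds for $O(\cdot)$.} Set
\[
s=(1-\ve)a>\sqrt2,\qquad\kappa=\ve a .
\]
By scaling, the mean of $|x|$ for the invariant density of $x\mapsto b-s|x|$ is $bm$, where $m\in(0,1)$ depends only on $s$. Let $b_*=(1+\kappa m)^{-1}$ and $T(x)=b_*-s|x|$. Let $\rho$ be the invariant density of $T$, and $\phi(x)=|x|-b_*m$. Then $\int\phi\rho=0$, $|\phi|\le1$ and $|\phi|_\gamma\le1$ for all $\gamma\le1$.

When $b_*+t\in[1-\kappa,1]$, the map $T_t=T+t$ sends $I$ into $I$. For a sequence $\bt=(t_n)_{n\ge0}$ of such numbers let $T_\bt^{j,n}=T_{t_{n-1}}\circ\dots\circ T_{t_j}$ and $T^n_\bt=T_\bt^{0,n}$. The corresponding push-forwards are $\cL$, $\cL_t$, $\cL_\bt^{j,n}$, $\cL_\bt^n$. Writing $\nu_x(g)=\frac1N\sum_ig(x_i)$, we have
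\begin{equation}\label{eq:driven}
(F_N^nx)_i=T^n_\bt(x_i),\qquad\text{where}\quad t_n=t_n(x)=-\kappa\,\nu_x(\phi\circ T_\bt^n).
\end{equation}
Under $\mu_N$ the process $(t_n)$ is stationary, with variance $\ve^2\bV_N$.

We will often use an elementary fact, valid for every tent map of slope $s>\sqrt2$.
\begin{itemize}
\item[(E)] Every interval has two consecutive images with $0$ in their interior, within a time that depends only on its length. All later images contain $[T^20,T0]$.
\end{itemize}
Indeed, until this happens the length grows by a factor $s^2/2$ every two steps.

The next lemma is in the spirit of \cite{KL}.

\begin{lem}\label{lem:LY}
There is $\theta<1$, depending only on $a$, such that for all $\bt$ and $n$
\begin{align}
&V(\cL^n_\bt h)\le C_\#\theta^nV(h)+C_\#\Big|\int h\Big|,\label{eq:LY}\\
&\|\cL_\bt^n\mu\|_1\le C_\#\theta^{(1-\alpha)n}\|\mu\|_\alpha\qquad\text{if }\mu(1)=0,\ \alpha\in[0,1].\label{eq:memory}
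\end{align}
Moreover $F_N$ has an invariant probability density, and any such density $H$ satisfies
\begin{equation}\label{eq:BVN}
\sum_{i=1}^N|\partial_iH|(\bR^N)\le C_\#N .
\end{equation}
\end{lem}
\begin{proof}
Let $\chi:\bR\to[1,\sqrt2]$ be Lipschitz, equal to $\sqrt2$ on $U=(-\frac18,\frac18)$ and to $1$ outside $[-\frac12,\frac12]$. Set $V_\chi(h)=\int\chi|Dh|$. The fold of $f$ creates in $f_*h$ a jump at $1$, of size at most
\[
a^{-1}(|h(0^+)|+|h(0^-)|)\le a^{-1}(|Dh|(U)+8\|h\|_1).
\]
Since $\chi\circ f+\Id_U\le\sqrt2\chi$, it follows that
\begin{equation}\label{eq:onestep}
V_\chi(f_*h)\le\tfrac{\sqrt2}aV_\chi(h)+8\|h\|_1 .
\end{equation}
The map $T_t$ is $f$ followed by an affine map of slope $1-\ve$ that moves the points of $I$ by at most $2\ve$. This affine map multiplies $V_\chi$ by at most $1+C_\#\ve$, and changes a density $h$ by at most $C_\#\ve V(h)$ in $L^1$. Thus $V(\cL_\bt^nh)\le C_\#\theta_0^nV(h)+C_\#\|h\|_1$ for some $\theta_0<1$.

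Since $f$ is mixing, \eqref{eq:onestep} gives a spectral gap (see \cite{Ba}). After increasing $\theta_0$, we therefore have $\|f_*^nh\|_1\le C_\#\theta_0^nV(h)$ when $\int h=0$. For such $h$,
\[
V(\cL_\bt^{2n}h)\le C_\#\theta_0^nV(\cL^n_\bt h)+C_\#\|\cL_\bt^nh\|_1\le C_\#(\theta_0^n+n\ve)V(h)\le\tfrac12V(h)
\]
for a fixed large $n$ and small $\ve$. This gives \eqref{eq:LY} when $\int h=0$, and the general case follows by subtracting a multiple of $\Id_I$.

For \eqref{eq:memory}, let $|g|\le1$ be continuous and let $\vf'$ be $g\circ T^n_\bt$ minus its average on $I$. By \eqref{eq:LY}, for $x<y$,
\[
|\vf(y)-\vf(x)|=\Big|\int g\,\cL_\bt^n\big(\Id_{[x,y]}-\tfrac{y-x}2\Id_I\big)\Big|\le C_\#\min\{\theta^n,y-x\}.
\]
Hence $|\vf|_\alpha\le C_\#\theta^{(1-\alpha)n}$, while $\cL^n_\bt\mu(g)=\mu(\vf')$.

Finally, let $\mathcal V(H)=\sum_i\int\chi(x_i)|\partial_iH|$. We have $F_N=\Phi\circ(f\times\dots\times f)$ with $\Phi$ linear and $\Phi^{-1}=(1-\ve)^{-1}(\mathrm{Id}-\ve\Pi)$, where all the entries of $\Pi$ are $1/N$. By the chain rule $\mathcal V(\Phi_*H)\le(1+C_\#\ve)\mathcal V(H)$. Applying $f$ to a coordinate $j\ne i$ does not increase the $i$-th term of $\mathcal V$, and for $j=i$ we have \eqref{eq:onestep}. So
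\[
\mathcal V((F_N)_*H)\le(1+C_\#\ve)\tfrac{\sqrt2}a\mathcal V(H)+C_\#N\|H\|_1 .
\]
Existence follows by compactness. To get \eqref{eq:BVN}, approximate $H$ in $L^1$ by smooth densities, iterate, and use the lower semicontinuity of the variation.
\end{proof}

In particular $V(\rho)\asymp1$. By compactness and uniqueness, $\rho$ depends continuously on $\ve$ in $L^1$. Moreover
\begin{equation}\label{eq:telescope}
\cL_\bt^n\rho-\rho=\sum_{j<n}\cL_\bt^{j+1,n}(\tau_{t_j}\rho-\rho).
\end{equation}
So Lemmas \ref{lem:transl} and \ref{lem:LY} give, for each probability density $h$ and $\alpha\in(0,1)$,
\begin{equation}\label{eq:close}
\|\cL^n_\bt h-\rho\|_1\le C_\#\theta^nV(h)+C_\#\sum_{j<n}\theta^{(1-\alpha)(n-j)}|t_j|^\alpha .
\end{equation}

\section{The response of one unit}\label{sec:one}
Define
\[
\psi_k=-D\rho(\phi\circ T^k),\qquad P(z)=1+\kappa\sum_{k\ge0}\psi_kz^{k+1}\quad(|z|<1).
\]
The $\psi_k$ are bounded by $V(\rho)$. They are the coefficients of the susceptibility function studied in \cite{Ba2, BMS}. The next lemma says that $P=0$ is the characteristic equation of the stationary state.

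\begin{lem}\label{lem:linear}
Let $h$ be a probability density of bounded variation, let $\bt,\bt'$ be two sequences, and set $h_j=\cL^j_{\bt'}h$. Then
\[
\int\phi\,(\cL_\bt^n-\cL_{\bt'}^n)h=\sum_{j<n}\psi_{n,j}(t_j-t_j'),
\]
where $|\psi_{n,j}|\le V(h_{j+1})$ and, for all $\gamma\in(0,1]$,
\[
\begin{split}
&|\psi_{n,j}-\psi_{n-1-j}|\le C_\#V(h_{j+1})\,(s^{n-j}\delta_{n,j})^\gamma,\\
&\delta_{n,j}=\|h_{j+1}-\rho\|_1+|t'_j|+\max_{j\le i<n}|t_i| .
\end{split}
\]
\end{lem}
\begin{proof}
We have $(\cL_\bt^n-\cL^n_{\bt'})h=\sum_j\cL_\bt^{j+1,n}(\tau_{t_j-t_j'}h_{j+1}-h_{j+1})$. Thus the identity holds with
\[
\psi_{n,j}=\omega_j(\phi\circ T_\bt^{j+1,n}),\qquad\omega_j=-\int_0^1\tau_{u(t_j-t_j')}Dh_{j+1}\,du .
\]
Clearly $\|\omega_j\|_1\le V(h_{j+1})$. With $k=n-1-j$ we have $|T_\bt^{j+1,n}-T^k|\le C_\#s^k\delta_{n,j}$. Since $|\phi|_\gamma\le1$, we can replace $T_\bt^{j+1,n}$ by $T^k$ within the stated error. By Lemma \ref{lem:transl}, $\|\omega_j+D\rho\|_{1+\gamma}\le C_\#V(h_{j+1})\delta_{n,j}^\gamma$. By Lemma \ref{lem:push}, $\cL^k$ has norm at most $s^{\gamma k}$ on $\cB_{1+\gamma}$.
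\end{proof}

To find zeros of $P$ we need the critical orbit $c_j=T^j0$. With the convention $T'(0)=-s$, let $d_i=1/(T^i)'(c_1)$ and $\Theta(z)=\sum_{i\ge0}d_iz^i$. Note that $\xi_j=c_j/b_*$ is the critical orbit of $x\mapsto1-s|x|$. We regard $\xi_j$ as a function of $s$. It is a nonzero polynomial on each of the finitely many intervals, called its {\em laps}, cut out by the zeros of $\xi_1,\dots,\xi_{j-1}$. The formula for $\rho$ and the growth of $\xi_j'$ below are classical \cite{ITN, BM}. I include the proof because uniform constants are needed.

\begin{lem}\label{lem:density}
We have $\Theta(1)=0$ and $\Theta(-1)\ge c_\#$. For some $w\asymp1$,
\[
\rho=w\sum_{i\ge0}d_i\Id_{(-\infty,c_{i+1}]},\qquad\psi_k=w\sum_{i\ge0}d_i|c_{i+k+1}| .
\]
On the laps, $|\xi_j'|\le C_\#s^j$ and $|\xi_j''|\le C_\#js^j$ for all $j$, and $|\xi'_j|\ge c_\#s^j$ for $j\ge C_\#$.
\end{lem}
\begin{proof}
Let $y_0>0$ be the fixed point of $T$ and $e_c=\Id_{(-\infty,c]}-\Id_{(-\infty,y_0]}$. Considering $c\ge0$ and $c<0$ separately, one finds
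\[
\cL e_c=\frac{e_{Tc}}{T'(c)}-\Big(\frac1s+\frac1{T'(c)}\Big)e_{c_1}.
\]
Hence $h_z=\sum_id_iz^ie_{c_{i+1}}$ satisfies $(1-z\cL)h_z=(1+z/s)\Theta(z)e_{c_1}$ for $z\in[-1,1]$. The downward jump of $h_z$ at $c_1$ is $1$, or $(1\pm z^qs^{-q})^{-1}$ if $0$ has period $q$. So $V(h_z)\asymp1$.

Integrating the identity at $z=1$ gives $\Theta(1)=0$. Thus $h_1$ is invariant, and $\rho=wh_1$ with $w\asymp 1$. For $z\in[-1,0]$, \eqref{eq:LY} shows that $(1-z\cL)^{-1}$ is uniformly bounded for the norm $V$. So $|\Theta|\ge c_\#$ on $[-1,0]$, and $\Theta(0)=1$ fixes the sign.

Differentiating $\xi_{j+1}=1-s|\xi_j|$ gives the upper bounds, and also
\[
d_j\xi'_{j+1}=\frac1s\sum_{i<j}d_i\xi_{i+1}=\frac1{sb_*w}+O(s^{-j}),
\]
since $w\sum_id_ic_{i+1}=\int\rho=1$.
\end{proof}

Let $\cU$ be the set of $\ve$ for which $P$ takes a negative value on $(-1,0)$. It is open, since the $\psi_k$ are bounded and continuous in $\ve$. We will also need the period two orbit of $T$, which is $y_\pm=b_*(1\pm s)/(1+s^2)$.

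\begin{lem}\label{lem:typical}
The set $\cU$ has full measure in $(0,\ve_0)$.
\end{lem}
\begin{proof}
Let $X_r(s)=\sum_{j\ge1}(-r)^j|\xi_j(s)|$. By Lemma \ref{lem:density}, for $r$ close to $1$,
\[
P(-r)=\kappa wb_*\Theta(-1/r)X_r(s)+O(1).
\]
So it suffices to prove that $\liminf_{r\to1}X_r(s)=-\infty$ for almost all $s$. We do this by a moment computation.\footnote{The idea that the $\xi_j$ behave like weakly dependent random variables is developed much further in \cite{Sc}.}

Let $L$ be large, $r=1-1/L$ and $l=\lceil\log^2L\rceil$. Call a quantity {\em negligible} if it decays faster than any power of $L$. Let $J$ be an interval of slopes with $|J|\asymp\exp(-L^{1/8})$ and right endpoint $\sigma$. Let $S(x)=1-\sigma|x|$, let $\varrho$ be its invariant density, and let $\bar\phi=|x|-\int|x|\varrho$. Expectations and $L^p$ norms refer to normalized Lebesgue measure on $J$. Then
\[
X_r=X+O(L^{1/4}),\qquad X=\sum_{L^{1/4}\le j\le L^2}(-r)^jY_j,\qquad Y_j=\bar\phi\circ\xi_j .
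\]

Let $N_n$ be the number of laps of $\xi_n$ in $J$, for $n\ge C_\#$. A lap whose image is shorter than $\frac14$ cannot contain zeros of both $\xi_n$ and $\xi_{n+1}$, so it splits into at most two laps of $\xi_{n+2}$. There are at most $C_\#\sigma^n|J|$ other laps, and each splits into at most four. Hence $N_{n+2}\le2N_n+C_\#\sigma^n|J|$. Since $\sigma^2>2$, we get $N_n\le C_\#\sigma^n|J|$ for $n\ge\frac12L^{1/4}$.

Let $\frac12L^{1/4}\le n\le2L^2$. By Lemma \ref{lem:density}, $\xi_n$ pushes the indicator of any subinterval of a lap to a density of variation $O(\sigma^{-n})$. Let $\bE_n$ be the conditional expectation on the dyadic partition of $J$ with mesh in $[\sigma^{-n},2\sigma^{-n})$. Applying \eqref{eq:LY} to each intersection of a lap with a dyadic interval,
\begin{equation}\label{eq:parmix}
\|\bE_n(g\circ S^k\circ\xi_n)\|_{L^1}\le C_\#\theta^k|g|_\infty\qquad\text{if }\int g\varrho=0 .
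\end{equation}
Also $|\xi_{n+k}-S^k\circ\xi_n|\le C_\#\sigma^k|J|$, and $|Y_j-\bE_{j+k}Y_j|\le C_\#\sigma^{-k}$.

It follows that, up to a negligible error in $L^4$,
\[
Y_j=\sum_{|k|\le l}(\bE_{j+k}-\bE_{j+k-1})Y_j,
\]
and the $k$-th term has $L^4$ norm at most $C_\#e^{-c_\#|k|}$. For fixed $k$ these terms are martingale differences in $j$. So Burkholder's inequality gives $\|X\|_{L^4}\le C_\#\sqrt L$. The same estimates show that $\bE X$ is negligible, and so is $\bE(Y_jY_{j+k})$ for $k>2l$. For $k\le2l$, \eqref{eq:parmix} with $n=j-l$ shows that $\bE(Y_jY_{j+k})-\int\bar\phi\cdot\bar\phi\circ S^k\varrho$ is negligible. Therefore
\[
\bE X^2=\tfrac L2(\Sigma(\sigma)+o(1)),\qquad\Sigma(\sigma)=\sum_{k\in\bZ}(-1)^k\int\bar\phi\cdot\bar\phi\circ S^{|k|}\varrho .
\]

The series converges uniformly, so $\Sigma$ is continuous. Let us check that $\Sigma>0$. By (E), $\varrho$ is bounded below on its support $[1-\sigma,1]$. So $g=\varrho^{-1}\sum_{k\ge1}(-1)^{k-1}S_*^k(\bar\phi\varrho)$ has bounded variation there. The function $\hat\phi=\bar\phi-g-g\circ S$ satisfies $S_*(\hat\phi\varrho)=0$, whence $\Sigma=\int\hat\phi^2\varrho$. If this vanished, we would have $\sum_{j=0}^3(-1)^j\bar\phi\circ S^j=g-g\circ S^4$ almost everywhere on the support. Take right limits at the periodic point $y_+/b_*$, where $S^4$ is increasing. This gives $|y_+|=|y_-|$, which is false.

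Now fix a compact interval of slopes. On it, $\bE|X|\ge\|X\|_{L^2}^3\|X\|_{L^4}^{-2}$ is of order $\sqrt L$, and hence so is the mean of the negative part of $X$. By the Paley--Zygmund inequality there is $c>0$ such that $X_r\le-c\sqrt L$ on a fraction at least $c$ of each $J$, for all large $L$. Thus no set of the form $\{\inf_rX_r\ge-K\}$ has a density point in the interior of our interval.
\end{proof}

Let $\ve\in\cU$. Then $P$ has a real zero $z_0$ in the unit disc, and $|z_0|>0.9$ because $\kappa$ is small. If $r\in(|z_0|,1)$ and $P$ has no zero on $|z|=r$, let $B$ be the Wiener norm of $1/P$ on that circle.\footnote{The Wiener norm of $\sum_{k\in\bZ}\beta_kz^k$ on $|z|=r$ is $\sum_k|\beta_k|r^k$. It is submultiplicative.} We call $\delta\in(0,1)$ {\em admissible} if, for some such $z_0$ and $r$,
\begin{equation}\label{eq:admissible}
\frac{B\kappa}{1-r}\,\delta^{(1-r)/4}\le\eta_0 .
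\end{equation}
Here $\eta_0$ is a small constant, depending only on $a$, which is fixed in \eqref{eq:smallE}. Every sufficiently small $\delta$ is admissible.

Next, let $\cR$ be the open set of those $\ve$ such that, for $\kappa^{-1/2}\le j\le\kappa^{-2}$,
\[
|c_j-y_+|<\kappa\ \text{ if $j$ is odd},\qquad|c_j-y_-|<\kappa\ \text{ if $j$ is even}.
\]
Set $M=\lceil\kappa^{-1/2}\rceil$, $p=wb_*\Theta(-1)/(1+s^2)$ and $\beta=\kappa p$. By Lemma \ref{lem:density}, $p\asymp1$, and for $\ve\in\cR$
\begin{equation}\label{eq:resonance}
\psi_k=(-1)^kp+O(\kappa)\qquad(M\le k\le\tfrac12\kappa^{-2}).
\end{equation}

\begin{lem}\label{lem:resonant}
The set $\cR$ meets $[\ve_1,2\ve_1]$ for all small $\ve_1$, and $\cR\subset\cU$. If $\ve\in\cR$ and $K\ge C_\#$, then $\delta=e^{-K/\kappa}$ is admissible.
\end{lem}
\begin{proof}
Let $J$ be the interval of slopes corresponding to $[\ve_1,2\ve_1]$. On $J$ we have $|\xi_{j+k}-f^k\circ\xi_j|\le C_\#2^k|J|$. Hence
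\[
|\xi_{j+2}(J)|\ge\tfrac{a^2}2|\xi_j(J)|-C_\#|J|\qquad\text{as long as }|\xi_j(J)|\le\tfrac14 .
\]
Fix a large $j_0$. For small $\ve_1$ the interval $J$ lies in a lap of $\xi_{j_0}$, so $|\xi_{j_0}(J)|/|J|$ is large by Lemma \ref{lem:density}. The lengths then grow geometrically, and $|\xi_j(J)|>\frac14$ for some $j\le C_\#\log(1/\ve_1)$. By (E), a bounded number of steps later $\xi_j(J)$ covers $[1-a,1]$ up to $O(\ve_1)$. By the intermediate value theorem, each of the equations $c_j=y_+$ and $c_j=y_-$ then has a solution in $J$. The one that matches the parity of $j$ gives a point of $\cR$.

Let $\ve\in\cR$, $r=(1+\beta/2)^{-1}$ and $P_0(z)=1+\beta z/(1+z)$. By \eqref{eq:resonance}, $P-P_0$ has Wiener norm $O(\sqrt\kappa)$ on $|z|=r$. Since $P_0(-r)=-1$, we get $P(-r)<0$, so $P$ has a zero in $(-r,0)$. Moreover
\[
\frac1{P_0(z)}=\frac1{1+\beta}\Big(1+\frac\beta{1+(1+\beta)z}\Big)
\]
has Wiener norm at most $3$. Hence $B\le4$. Since $1-r\asymp\kappa$, \eqref{eq:admissible} holds for large $K$.
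\end{proof}

For $\ve\in\cR$ we set $\delta=e^{-K/\kappa}$ and $W=\lceil K'/\kappa\rceil$. The constants $K$ and $K'$ depend only on $a$, and are so large that $\delta$ is admissible and
\[
\delta\le s^{-3/\beta},\qquad s^{-W}\le\delta,\qquad\theta^W\le\delta^3 .
\]

\begin{lem}\label{lem:trap}
Let $\ve\in\cR$. Suppose that $|t_n|\le\delta$ for $0\le n<W$, and
\begin{equation}\label{eq:pseudo}
\Big|t_n+\kappa\int\phi\,\cL_\bt^{n-W,n}\rho\Big|\le\delta^2\qquad(W\le n\le n').
\end{equation}
If $|t_n|>\delta$ for some $n\le n'$, then $|t_{n'}|\ge\delta^2$.
\end{lem}
\begin{proof}
Redefining $t_n$ for $n>n'$, we may assume \eqref{eq:pseudo} for all $n\ge W$. Let $u_n=(-1)^nt_n$ and $\bar A=s^{-1/(2\beta)}$. We first show that, at amplitude $A$, a unit remembers the last $\log_s(1/A)$ values of the field. More precisely, suppose $|u_j|\le A$ on $[n-W,n)$, with $A\in[\delta,\bar A]$, and let $L=\lfloor\log_s(1/A)\rfloor$. We claim that
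\begin{equation}\label{eq:renewal}
\Big|u_n-\beta\sum_{k=1}^Lu_{n-k}\Big|\le C_\#\sqrt\kappa\,A .
\end{equation}
Note that $L\le W$ and $\frac13\le\beta L\le C_\#$.

By \eqref{eq:telescope}, the integral in \eqref{eq:pseudo} equals $\sum_{k<W}R_k$. Here, with $t=t_{n-1-k}$,
\[
R_k=\int\phi\,\cL_\bt^{n-k,n}(\tau_t\rho-\rho),\qquad\tau_t\rho-\rho=w\operatorname{sgn}(t)\sum_id_i\Id_{J_i},
\]
and $J_i$ is the interval between $c_{i+1}$ and $c_{i+1}+t$. The $l$-th image of $J_i$ lies within $C_\#s^lA$ of $c_{i+1+l}$. Choose $L'=L-O(1)$, $L'<L$, such that this distance is at most $\frac1{20}$ for $l\le L'$. For $k\le L'$ we have $R_k=t\psi_k+O(s^kA^2)$. So \eqref{eq:resonance} gives
\[
\sum_{k\le L'}R_k=p\sum_{k<L}(-1)^kt_{n-1-k}+O(MA).
\]

For $k>L'$ we use $\cB_\alpha$ with $\alpha=1-1/M$. Let $S=T_\bt^{n-k,n-k+L'}$. If $i\le W$ and $M\le l\le L'$, then $|c_{i+1+l}|>\frac1{10}$, so the $l$-th image of $J_i$ avoids $0$. Hence $S$ has at most $2^M$ affine pieces on $J_i$, and by Lemma \ref{lem:push}
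\[
\|S_*\Id_{J_i}\|_\alpha\le2s^{-(1-\alpha)L'}A^\alpha\le C_\#A .
\]
By \eqref{eq:LY} and Lemma \ref{lem:transl}, the indices $i>W$ contribute $O(s^{-W})=O(A)$ in total. So $\|S_*(\tau_t\rho-\rho)\|_\alpha\le C_\#A$, and \eqref{eq:memory} yields $|R_k|\le C_\#A\theta^{(k-L')/M}$. These terms add up to $O(MA)$, which proves \eqref{eq:renewal}.

The rest of the proof uses only \eqref{eq:renewal}. Taking $A=\bar A$, for which $\beta L\le\frac12$, we see by induction that $|u_n|\le\bar A$ for all $n$. Given $n,A,L$ as above, define $v_j=u_j$ for $j<n$ and $v_j=\beta\sum_{k=1}^Lv_{j-k}$ for $j\ge n$. Then
\begin{equation}\label{eq:delay}
v_{j+1}-v_j=\beta(v_j-v_{j-L})\qquad(j\ge n).
\end{equation}
For each $q$ there is $C_q$, depending only on $a$ and $q$, such that for small $\kappa$
\begin{equation}\label{eq:compare}
|v_j|\le C_qA,\qquad|u_j-v_j|\le C_q\sqrt\kappa\,A\qquad(n\le j\le n+qW).
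\end{equation}
Indeed, the first bound is Gronwall's lemma, since $\beta W\le C_\#$. As long as $|u-v|\le A$, we can apply \eqref{eq:renewal} with $A$ replaced by $\min\{(C_q+1)A,\bar A\}$. This changes $L$ by a bounded amount, and Gronwall's lemma gives the second bound, with a larger $C_q$.

Call $n$ {\em good} if $A=\max_{[n-W,n)}u\ge\delta$ and $\min_{[n-W,n)}u\ge A/\Lambda$, where $\Lambda$ is a large constant depending only on $a$.

Let $n$ be the first time at which $|u_n|>\delta$. Changing the sign of $u$, we may assume $u_n>\delta$. Use \eqref{eq:compare} with $A=\delta$, and let $g_j=\max\{\delta,v_n,\dots,v_j\}-v_j$. Then $g_n\le C_\#\sqrt\kappa\,\delta$, and \eqref{eq:delay} gives $g_{j+1}\le(1+\beta)g_j$. Therefore $\delta/2\le u_j\le C_\#\delta$ on $[n,n+W)$, and $n+W$ is good.

Now let $n$ be any good time, with maximum $A$. Then $v>0$, so $v_{j+1}\le(1+\beta)v_j$ for $j\ge n$. It follows that, for $j\ge n+L$ and $0\le k\le L/2$,
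\[
v_j\ge\beta\sum_{L/2\le l\le L}v_{j-l}\ge c_\#v_{j-k}.
\]
Since $W\le C_\#L$, on each window of length $W$ after time $n+L$ we have $\max v\le C_\#\min v$, with a constant independent of $\Lambda$. We take $\Lambda$ at least twice this constant.

Next, the minimum of $v$ over a block of length $\lfloor L/2\rfloor$ is at least $\frac17$ of its minimum over the previous block. So $v\ge cA$ on $[n,n+qW]$, where $c>0$ depends only on $a$ and $q$. If $\beta L\ge2$, the minimum of $v$ over consecutive blocks of length $L$ at least doubles. We can thus fix $q\ge2$, depending only on $\Lambda$, such that in this case $v\ge2\delta$ on $[n+(q-1)W,n+qW)$. If $\beta L<2$ the same bound holds, because $cA\ge cs^{-2/\beta-1}\ge2\delta$.

By \eqref{eq:compare}, $u=(1+O(\sqrt\kappa))v$ on $[n,n+qW]$. Hence $u\ge\delta^2$ there, and $n+qW$ is good. The lemma follows by induction.
\end{proof}

\section{Many units}\label{sec:many}
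In this section $\ve$ is fixed and $N\to\infty$. Divide $I^N$ into cubes of side $N^{-2}$. Let $\tilde\mu_N$ be the measure that is uniform on each cube and gives it the same mass as $\mu_N$. By \eqref{eq:BVN}, $\tilde\mu_N$ is within $C_\#/N$ of $\mu_N$ in total variation. Under $\tilde\mu_N$, given the cube $Q=\prod_iI_i$, the coordinates are independent, and the mean of $\nu_x$ is the density $h_Q=N\sum_i\Id_{I_i}$. Note that $V(h_Q)\le2N^2$. Let $n_0$ be the least integer with $\theta^{n_0}\le N^{-3}$, and let $\eta_N=N^{-1/2}\log^3N$.

\begin{lem}\label{lem:sample}
With $\tilde\mu_N$-probability tending to one, for all $n\le\log^2N$ and all $\bt,\bt'$, the functions $g=\phi\circ T^n_\bt$ and $g=\phi\circ T_\bt^n-\phi\circ T_{\bt'}^n$ satisfy
\[
|(\nu_x-h_Q)(g)|\le\eta_N\big(|g|_\infty+e^{-\log^2N}\big).
\]
\end{lem}
\begin{proof}
For fixed $Q$ and $g$, Hoeffding's inequality bounds the probability of a deviation larger than $\eta_N|g|_\infty$ by $2\exp(-\frac12\log^6N)$. Restrict the $t_j,t_j'$ to a grid of mesh $\exp(-3\log^2N)$. This leaves at most $\exp(C_\#\log^4N)$ functions, and changes each $g$ by at most $C_\#\exp(-2\log^2N)$. Take a union bound.
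\end{proof}

Since the lemma is uniform in $\bt$, it applies to the actual sequence \eqref{eq:driven}. Together with \eqref{eq:LY} it shows that, with $\mu_N$-probability tending to one,
\begin{equation}\label{eq:finite}
\Big|t_n+\kappa\int\phi\,\cL_\bt^{n-k,n}\rho\Big|\le C_\#\theta^k+\eta_N\qquad(k\ge0,\ n_0+k\le n\le\log^2N).
\end{equation}

\begin{lem}\label{lem:escape}
Let $\ve\in\cU$ and let $\delta$ be admissible. There is $K_\ve$ with the following property. If $\bV_N\to0$ along a sequence of $N$, then along that sequence $t_0\to0$ in probability, and
\[
\mu_N\big(|t_n|\le\delta\text{ for all }n\le K_\ve\log N\big)\to0 .
\]
\end{lem}
\begin{proof}
Let $\bar t$ be a limit point of the means of $t_0$. Letting $N\to\infty$ and then $k\to\infty$ in \eqref{eq:finite}, we get $\bar t=-\kappa m\bar t$, so $\bar t=0$. By stationarity, $t_n\to0$ in probability, uniformly in $n$.

For the second claim we show that two nearby initial conditions are unlikely both to stay close to the stationary state. Let $z_0,r,B$ be as in \eqref{eq:admissible}. Let $n_1\asymp\log N$ be the least integer with $2^{n_0}(0.9s)^{-n_1}\le N^{-4}$. Since $\ve_0$ is small, $(a/s)^{n_1}\le N^{1/8}$. Choose $K_\ve$ so that $n_2=\lfloor K_\ve\log N\rfloor$ satisfies $r^{n_2-n_1}\le N^{-1}$.

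Fix $\ell_*\in(0,1)$, and subdivide the cubes into small cubes of side $\ell$, with $\ell_*/2\le s^{n_1}\ell\le\ell_*$. Choose a small cube $\prod_iJ_i\subset Q$ according to $\tilde\mu_N$, and then three independent uniform points $x,x',x''$ in it. Let $\bt,\bt',\bt''$ be their sequences \eqref{eq:driven}, and let
\[
\cE=\{|t_n|\le\delta\text{ and }|t_n'|\le\delta\text{ for all }n\le n_2\}.
\]
By the Cauchy--Schwarz inequality, the probability in the statement is at most $\bP(\cE)^{1/2}+o(1)$. So it suffices to prove $\limsup\bP(\cE)\le C_\#\ell_*$. For a sequence $u=(u_n)_{n\ge0}$ write $[u]_\lambda=\sum_n\lambda^{n-n_1}|u_n|$. Below $\lambda\in\{0.9,|z_0|,r\}$, and $O_\bP$, $o_\bP$ denote orders of magnitude in probability.

We start by deriving an equation for $\Delta=\bt-\bt'$. The proof of Lemma \ref{lem:sample} also applies to the centered variables $\phi(T^n_{\mathbf u}x_i)-\phi(T^n_{\mathbf u}x''_i)$, which are independent given $Q$. It shows that, with probability tending to one, $|(\nu_x-\nu_{x''})(\phi\circ T^n_{\mathbf u})|\le\eta_Ns^n\ell$ for all sequences $\mathbf u$ and all $n\le n_2$. Then $\Gamma_n=|T^n_\bt-T^n_{\bt''}|_\infty$ satisfies
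\[
\Gamma_{n+1}\le s\Gamma_n+|t_n-t''_n|\le a\Gamma_n+\kappa\eta_Ns^n\ell .
\]
Since $\kappa=a-s$, we obtain $\Gamma_n\le\eta_N\ell a^n\le N^{-1/4}a^{n-n_1}$. By Lemma \ref{lem:sample},
\begin{equation}\label{eq:freeze}
\begin{split}
&\sum_{n\le n_2}\lambda^{n-n_1}\big|(\nu_x-h_Q)(\phi\circ T_\bt^n-\phi\circ T_{\bt''}^n)\big|\\
&\qquad\le\eta_N\sum_{n\ge0}\lambda^{n-n_1}\big(\min\{1,N^{-1/4}a^{n-n_1}\}+e^{-\log^2N}\big)=o(N^{-1/2}),
\end{split}
\end{equation}
because the last sum is bounded by a negative power of $N$. The same holds for $x'$.

Let $P*\Delta$ be the convolution of $\Delta$ with the Taylor coefficients of $P$. From \eqref{eq:driven} and Lemma \ref{lem:linear}, with $h=h_Q$, we get
\begin{equation}\label{eq:volterra}
P*\Delta=-\kappa\zeta+E+R,\qquad[R]_\lambda=o_\bP(N^{-1/2}),
\end{equation}
where
\[
\zeta_n=(\nu_x-\nu_{x'})(\phi\circ T^n_{\bt''}),\qquad E_n=\kappa\Id_{n\le n_2}\sum_{n_0\le j<n}(\psi_{n-1-j}-\psi_{n,j})\Delta_j .
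\]
Indeed, $R$ collects three kinds of terms. The first kind is bounded in \eqref{eq:freeze}. The second consists of the terms with $j<n_0$. For these $|\Delta_j|\le a^j\ell$ and $|\psi_{n,j}|\le C_\#N^2$, so they contribute $O(N^{-1})$ by the choice of $n_1$. The third consists of the terms with $n>n_2$, where $|R_n|\le C_\#n$. They contribute $O(N^{-1}\log N)$.

Given the small cube and $x''$, $\zeta_n$ is an average of $N$ independent centered variables bounded by $\min\{1,s^{n-n_1}\}$. Hence $[\zeta]_\lambda=O_\bP(N^{-1/2})$.

Next we bound $\Delta$ and $E$. Note that $[\Delta]_\lambda<\infty$, since $\Delta$ is bounded. For $j\ge n_0$ we have $V(h_{j+1})\le C_\#$. So $[E]_{0.9}+[P*\Delta-\Delta]_{0.9}\le C_\#\kappa[\Delta]_{0.9}$, and \eqref{eq:volterra} gives
\begin{equation}\label{eq:past}
[\Delta]_{0.9}+[E]_{0.9}=O_\bP(N^{-1/2}).
\end{equation}
On $\cE$, \eqref{eq:close} with $\alpha=\frac12$ gives $\delta_{n,j}\le C_\#\sqrt\delta$ for $n_0\le j<n\le n_2$. We use Lemma \ref{lem:linear} with the exponent defined by $s^\gamma=r^{-1/2}$, so that $(1-r)/2\le\gamma\le1$. Then
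\begin{equation}\label{eq:smallE}
[E]_r\le C_\#\kappa\,\delta^{\gamma/2}\sum_{k\ge1}r^{k/2}\,[\Delta]_r\le\frac{C_\#\eta_0}B[\Delta]_r\le\frac1{2B}[\Delta]_r,
\end{equation}
where the last inequality fixes $\eta_0$. On the other hand $[\Delta]_r\le B[P*\Delta]_r$ by the definition of $B$. Hence
\begin{equation}\label{eq:future}
\Id_\cE\big([\Delta]_r+[E]_r\big)=O_\bP(N^{-1/2}).
\end{equation}

If $n-n_1$ and $j-n_1$ are fixed, then $\delta_{n,j}\to0$ in probability, by \eqref{eq:close} and the first part of the proof. By \eqref{eq:past}, $\sum_{j<n_1-k}|\Delta_j|\le0.9^kO_\bP(N^{-1/2})$. So $E_n=o_\bP(N^{-1/2})$ when $n-n_1$ is fixed. Since $0.9<|z_0|<r$, \eqref{eq:past} and \eqref{eq:future} control the two tails of the series $[E]_{|z_0|}$. Therefore $\Id_\cE[E]_{|z_0|}=o_\bP(N^{-1/2})$.

Now multiply \eqref{eq:volterra} by $z_0^{n-n_1}$ and sum over $n$. The left side vanishes, since $P(z_0)=0$. Thus
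\begin{equation}\label{eq:Z}
\Id_\cE Z_N\to0\ \text{ in probability},\qquad Z_N=\frac1{\sqrt N}\sum_{i=1}^N\big(G_N(x_i)-G_N(x_i')\big),
\end{equation}
where $G_N=\sum_{n\ge0}z_0^{n-n_1}\phi\circ T^n_{\bt''}$. Given the small cube and $x''$, the summands in $Z_N$ are independent, centered and bounded uniformly in $N$. It remains to see that they are not degenerate.

The continuous function $G=\sum_{k\ge0}z_0^k\phi\circ T^k$ is even, and $G=\phi+z_0G\circ T$. If it were affine on an interval, it would be affine on all its images. By (E) and evenness, it would be constant on two consecutive images, and then $\phi$ would be constant on an interval. So $G$ is affine on no interval. By compactness, its mean square distance from the affine functions is bounded below on intervals with length in $[\ell_*/2,\ell_*]$.

Call $i$ {\em regular} if $T_{\bt''}^{n_1}$ is affine on $J_i$. In that case, as a function of $y=T^{n_1}_{\bt''}x_i$, $G_N$ is an affine function plus $\sum_kz_0^k\phi\circ T_{\bt''}^{n_1,n_1+k}$. This sum converges uniformly to $G$, in probability. So, with probability tending to one, the variance of $G_N$ on $J_i$ is bounded below for all regular $i$.

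If $i$ is not regular, then $|(F_N^nx'')_i|\le s^n\ell$ for some $n<n_1$. By \eqref{eq:BVN}, $\sum_i\mu_N(|x_i|\le u)\le C_\#Nu$ for all $u>0$. By stationarity and Markov's inequality, at least half of the indices are regular with probability at least $1-C_\#\ell_*-o(1)$. The Berry--Esseen theorem then gives
\[
\lim_{\eta\to0}\limsup_{N}\bP(|Z_N|\le\eta)\le C_\#\ell_* .
\]
Together with \eqref{eq:Z}, this yields $\limsup\bP(\cE)\le C_\#\ell_*$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}]
The claims on the size of $\cU$ and $\cR$ are Lemmas \ref{lem:typical} and \ref{lem:resonant}.

Let $\ve\in\cU$, let $\delta$ be admissible, and suppose that $\bV_N\log N\to0$ along a sequence. By Lemma \ref{lem:escape} the mean of $t_0$ tends to zero. By Chebyshev's inequality and stationarity, $\max_{n\le K_\ve\log N}|t_n|\to0$ in probability. This contradicts the second claim of that lemma, and proves (a).

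Let $\ve\in\cR$, take $\delta$ and $W$ as in Lemma \ref{lem:trap}, and suppose that $\bV_N\to0$ along a sequence. Set $n'=\lfloor\log^2N\rfloor$. By Lemma \ref{lem:escape} and stationarity, with probability tending to one,
\[
\max_{n_0\le n<n_0+W}|t_n|\le\delta,\qquad\max_{n_0+W\le n\le n'}|t_n|>\delta,\qquad|t_{n'}|<\delta^2 .
\]
By \eqref{eq:finite} with $k=W$, inequality \eqref{eq:pseudo} holds for $n_0+W\le n\le n'$, again with probability tending to one. Lemma \ref{lem:trap}, applied from time $n_0$, shows that these events are incompatible. This proves (b).
\end{proof}

The same estimates give two complements. The first explains why the effect is hard to observe. The second concerns the infinite system, in which a probability density evolves by $h_{n+1}=\cL_{t_n}h_n$ with $t_n=-\kappa\int\phi h_n$, and $\rho$ is the only stationary density.

\begin{thm}\label{thm:main2}
For every $\ve\in(0,\ve_0)$ we have $\limsup_{N\to\infty}\bV_N\le e^{-c_\#/\ve}$. If $\ve\in\cU$ and $\delta$ is admissible, then there are probability densities $h_0$, with $V(h_0-\rho)$ arbitrarily small, whose orbits in the infinite system satisfy $\sup_n|t_n|>\delta$.
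\end{thm}
\begin{proof}
Let $A=\limsup_N\int|t_0|\,d\mu_N$. By \eqref{eq:finite}, \eqref{eq:close}, stationarity and Jensen's inequality, $A\le C_\#\kappa(1-\alpha)^{-1}A^\alpha$ for all $\alpha\in(0,1)$. Choose $1-\alpha\asymp\kappa$ so that the factor in front of $A^\alpha$ is $\frac12$. Then $A\le2^{-1/(1-\alpha)}$, which gives the first claim.

Since $G$ is not constant, there is a smooth probability density $\bar h$ such that $\int G(\bar h-\rho)\ne0$. Let $h_0=\rho+\eta(\bar h-\rho)$, and suppose that $\sup_n|t_n|\le\delta$ along a sequence $\eta\to0$. Lemma \ref{lem:linear}, with $h=\rho$ and $\bt'=0$, gives $P*\bt=-\kappa\eta\zeta+E$. Here $\zeta_n=\int(\bar h-\rho)\,\phi\circ T^n_\bt$, and $E$ is defined as before with $n_0=n_1=0$ and $n_2=\infty$. As in \eqref{eq:smallE} and \eqref{eq:future}, $[\bt]_r+[E]_r=O(\eta)$. Hence $E_n=o(\eta)$ for each $n$, and $[E]_{|z_0|}=o(\eta)$. Evaluating at $z_0$, dividing by $\eta$ and letting $\eta\to0$, we get $\int G(\bar h-\rho)=0$, a contradiction.
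\end{proof}

\end{document}
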